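\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Rt}{\widetilde{\mathbb R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}^2}
\newcommand{\CPb}{\overline{\mathbb{C}\mathrm{P}}{}^2}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Div}{div}

\title{The minimal genus of characteristic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A characteristic surface $F$ of positive square in a closed oriented smooth $4$-manifold $X$ has genus at least $\frac14(F\cdot F-\sigma(X))-2b^+(X)$. The coefficient $\frac14$ is optimal; the $10/8$-theorem gives $\frac18$, and the $11/8$-conjecture would give $\frac3{16}$. This solves the minimal genus problem for primitive classes in $m\CP\#n\CPb$, $m,n\ge2$, up to an additive constant, and exactly for $m=n=2$.
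\end{abstract}

\maketitle

\section{Introduction}

We prove a genus bound which holds in every closed $4$-manifold.

\begin{theorem}\label{main}
Let $X$ be a closed connected oriented smooth $4$-manifold, and let $F\subset X$ be a smooth closed connected oriented characteristic surface of genus $g$ with $F\cdot F>0$. Then
\[
g\ \ge\ \frac{F\cdot F-\sigma(X)}4-2b^+(X).
\]
If $b^+(X)\le2$, or if $b^+(X)=3$ and $F\cdot F\equiv\sigma(X)\bmod16$, then
\[
g\ \ge\ \frac{F\cdot F-\sigma(X)}4-b^+(X).
\]
\end{theorem}

A surface is \emph{characteristic} if its mod $2$ class is dual to $w_2(X)$. The number
\[
r=\tfrac18\bigl(F\cdot F-\sigma(X)\bigr)
\]
is then an integer, and the two inequalities read $g\ge2r-2b^+$ and $g\ge2r-b^+$. Surfaces of negative square are covered by reversing the orientation of $X$.

The question of how small $g$ can be goes back to Kervaire and Milnor \cite{KeM}, who showed that $r$ is even if $g=0$. It is one of the basic cases of the minimal genus problem surveyed in \cite{L}. The bounds coming from branched coverings \cite{Ro,HS,B1} require a divisible class. The adjunction inequalities \cite{KM1,MST,S} require a non-vanishing invariant of $X$, or $b^+=1$. For a primitive characteristic class in a general $X$, the best estimates we know come from Furuta's $10/8$-theorem \cite{Fu} and its additive refinements, applied to a spin manifold built from $(X,F)$; cf.\ \cite{Y,L}. For even $r>0$ the $10/8$-theorem gives $g\ge r-b^++2$, and the $11/8$-conjecture would give $g\ge\frac32r-b^++1$.

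The slope $2$ is familiar when $b^+=1$, where the complement of $F$ is negative semidefinite. It is the slope in the inequalities of Fr{\o}yshov \cite{Fr} and Rasmussen \cite{Ra}, and in the involutive refinement of Juh\'asz and Zemke \cite{JZ}. Theorem \ref{main} says that it persists for all $b^+$. It cannot be improved, as the next theorem shows. We write $G(\xi)$ for the least genus of a smooth connected surface representing a class $\xi$.

\begin{theorem}\label{sharp}
Let $X=m\CP\#n\CPb$, where either $m,n\ge2$, or $n=1$ and $3\le m\le9$. Let $\xi\in H_2(X)$ be primitive and characteristic, with $\xi^2>0$ and $r=\frac18(\xi^2-m+n)\ge m$. Then
\[
2r-2m\ \le\ G(\xi)\ \le\ 2r-m .
\]
If $m=2$, or if $m=3$ and $r$ is even, then $G(\xi)=2r-m$.
\end{theorem}

With the opposite orientation, the case $n=1$ concerns classes of negative square in the plane blown up at $m$ points. For $m,n\ge2$, Wall \cite{W2} showed that every primitive class which is not characteristic is represented by a sphere. So we can account for all primitive classes.

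\begin{corollary}\label{cor}
Fix $m,n\ge2$. For primitive characteristic classes in $m\CP\#n\CPb$, the difference $G(\xi)-\frac14|\xi^2|$ is bounded. For every primitive class in $2\CP\#2\CPb$,
\[
G(\xi)=\begin{cases}
\frac14|\xi^2|-2&\text{if $\xi$ is characteristic and }|\xi^2|\ge16,\\
1&\text{if $\xi$ is characteristic and }|\xi^2|=8,\\
0&\text{otherwise.}
\end{cases}
\]
\end{corollary}

By contrast, all these classes are represented by locally flat surfaces of genus at most one \cite{LW}.

The proof of Theorem \ref{main} also passes to a spin manifold, but it keeps track of the tori which come from the handles of $F$. By an \emph{essential product of genus $g$} in a $4$-manifold $Z$ we mean a submanifold $V\cong S^1\times H$, where $H$ is an orientable $3$-dimensional handlebody of genus $g$, such that $H_2(V;\R)\to H_2(Z;\R)$ is injective. It contains essential products of all smaller genera.

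\begin{proposition}\label{surgery}
Let $X$ and $F$ be as in Theorem \ref{main}, with $r$ even. Then there is a closed connected spin $4$-manifold $Z$ which contains an essential product of genus $g$ and has
\[
b_1(Z)=0,\qquad\sigma(Z)=-8r,\qquad b^+(Z)=b^+(X)+g-1 .
\]
\end{proposition}

The main step is a $10/8$-inequality in which the part of $b^+$ due to an essential product counts only half.

\begin{proposition}\label{teneight}
Let $Z$ be a closed connected spin $4$-manifold with $b_1(Z)=0$ containing an essential product of genus $g$. Put $p=-\frac1{16}\sigma(Z)-\lceil g/4\rceil$. If $p\ge1$, then $b^+(Z)-g\ge2p+1$.
\end{proposition}

For $g=0$ this is Furuta's theorem. For $g\ge1$ we use a family of perturbed Seiberg--Witten equations. Let $\Sigma=\partial H$ and $Y=\partial V=S^1\times\Sigma$, and let $\theta$ be the coordinate on $S^1$. Give $Z$ a metric which is a product on $S^1\times H$ and on a two-sided collar of $Y$. Let $Z_T$ be the result of inserting a neck $[0,T]\times Y$.

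Let $P$ be the $g$-dimensional space of harmonic $1$-forms on $\Sigma$ whose classes extend over $H$. Since $H^2(Z;\R)\to H^2(V;\R)$ is onto, there are closed $2$-forms $\omega_\eta$ on $Z$, linear in $\eta\in P$, which equal $d\theta\wedge\eta$ near $Y$. We extend them over the neck by the same formula. Fix also a closed ball $B$ in the interior of $V$. The equations, for a real $1$-form $a$ and a positive spinor $\phi$, are
\begin{equation}\label{SW}
D_a\phi=0,\qquad d^+a=q(\phi)+\omega_\eta^++\rho_\eta .
\end{equation}
Here $D_a=D+ia\cdot$ is the twisted Dirac operator. The self-dual form $q(\phi)$ is defined by $\la i\vartheta\cdot\phi,\phi\ra=4\la\vartheta,q(\phi)\ra$ for all real $2$-forms $\vartheta$. The term $\rho_\eta$ is a self-dual form supported in $B$ and linear in $\eta$, still to be chosen.

Gauge transformations act by $e^{if}(a,\phi)=(a-df,e^{if}\phi)$. Given $(a,\phi)$, let $df$ be the $L^2$-orthogonal projection of $a|_B$ to the exact forms on $B$, with $\int_Bf=0$, and put
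\[
\Phi(a,\phi)=e^{if}\phi|_B\in L^2(B;S^+).
\]
A gauge transformation multiplies $\Phi$ by a constant of modulus one.

\begin{proposition}\label{cut}
One can choose the metric, the forms $\rho_\eta$, the length $T$, and a bounded quaternionic linear map $\pi\colon L^2(B;S^+)\to\HH^{\lceil g/4\rceil}$, so that $\pi\Phi(a,\phi)\ne0$ for every solution of \eqref{SW} on $Z_T$ with $|\eta|=1$.
\end{proposition}

The reason is that for large $T$ a solution is close, on $V$, to a solution on $V$ with a cylindrical end. For each $\eta\ne0$ the latter solutions are irreducible and have expected dimension zero. So over the sphere $|\eta|=1$ they form a set of dimension at most $g-1$, however large the moduli space on $Z_T$ may be. To deduce Proposition \ref{teneight}, we treat $\eta$ as an unknown in the unit ball and add the equation $\pi\Phi=0$.

Theorem \ref{main} now follows. Write $b=b^+(X)\ge1$, and suppose first that $r$ is even. By Propositions \ref{surgery} and \ref{teneight}, either $r\le2\lceil g/4\rceil$ or $b-1\ge r-2\lceil g/4\rceil+1$. For $b\ge2$ both alternatives imply $2\lceil g/4\rceil\ge r-b+2$. Hence
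\begin{equation}\label{even1}
g\ge2r-2b+1\qquad\text{if $r$ is even and }b\ge2 .
\end{equation}
For $b\le3$ put $g'=g+b-3\le g$, so that $b^+(Z)=g'+2$. If $g'\ge0$, Proposition \ref{teneight} for an essential product of genus $g'$ gives $r\le2\lceil g'/4\rceil$, and so $g'\ge2r-3$. If $g'<0$, Furuta's theorem gives $r\le0$. In both cases
\begin{equation}\label{even2}
g\ge2r-b\qquad\text{if $r$ is even and }b\le3 .
\end{equation}
These two inequalities prove the theorem for even $r$. If $r$ is odd, take the connected sum of $(X,F)$ with a smooth cubic in $\CP$. This raises each of $g$, $r$ and $b$ by one. Then \eqref{even1} gives $g\ge2r-2b$, and for $b\le2$ inequality \eqref{even2} gives $g\ge2r-b$.

\section{Surgery along a characteristic surface}

\begin{proof}[Proof of Proposition \ref{surgery}]
Blow up $F\cdot F$ points of $F$. The proper transform is characteristic and has square zero. The new manifold has signature $-8r$ and the same $b^+$. The complement of the proper transform carries a spin structure which does not extend across it \cite{KT}.

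Choose loops, disjoint from the proper transform and from an exceptional sphere, which represent a basis of the first real homology. Perform surgery along them, with the framings for which the spin structure extends. We obtain a closed manifold $X'$ with $b_1(X')=0$ and unchanged $b^\pm$.

Let $W\subset X'$ be the exterior of the surface, so that $\partial W\cong S^1\times\Sigma$, where $\Sigma$ has genus $g$. The meridian bounds a punctured exceptional sphere. Hence $b_1(W)=0$. Also $\sigma(W)=-8r$.

The spin structure on $\partial W$ is the product of the non-bounding structure on $S^1$ and a spin structure on $\Sigma$. Suppose that the latter has Arf invariant one. Then $\Sigma$ is spin cobordant to the torus with its Lie framing. Attaching to $W$ the product of $S^1$ with this cobordism, we get a spin manifold of signature $-8r$ bounded by the Lie-framed $3$-torus. The Rokhlin invariant of that $3$-torus is $8\bmod16$ \cite{K}, whereas $r$ is even. So the Arf invariant is zero, and the spin structure on $\Sigma$ extends over a handlebody $H$.

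Put $V=S^1\times H$ and $Z=W\cup V$. This manifold is spin and has signature $-8r$. Since $H_1(\partial V)\to H_1(V)$ is onto, $b_1(Z)=0$. We have $\chi(Z)=\chi(X')+2g-2$, which gives $b^+(Z)=b^+(X)+g-1$. Finally, $H_3(Z,V;\R)\cong H^1(W;\R)=0$, so $V$ is essential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The lower bounds are those of Theorem \ref{main}. For the upper bound put $s=r-m+1\ge1$. In $\CP\#\CPb$, with the usual basis $h,e$, the class $(2s+1)h-(2s-1)e$ has square $8s$ and is represented by a smooth algebraic curve of genus $2s-1$. Take its connected sum with $m-1$ cubics in $\CP$ and $n-1$ lines in $\CPb$. The result has genus $2r-m$. Its class $\xi_0$ is primitive and characteristic, and $\xi_0^2=\xi^2$.

We claim that an automorphism of the lattice $H_2(X)$ takes $\xi_0$ to $\xi$. The lattice $\xi^\perp$ is even, of signature $(m-1,n)$, so it is indefinite of rank at least $3$. Choose $y$ with $y\cdot\xi=1$; then $y^2$ is odd. The discriminant group of $\xi^\perp$ is cyclic of order $\xi^2$. It is generated by $y-\xi/\xi^2$, whose square is $1-1/\xi^2\bmod2$. The same holds for $\xi_0$.

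By Nikulin \cite[Theorem 1.14.2]{N}, an even indefinite lattice of rank at least $3$ with cyclic discriminant group is determined by its signature and discriminant form, and every automorphism of that form is induced by an isometry. So there is an isometry $\xi_0^\perp\to\xi^\perp$ which matches the two generators. It extends to $H_2(X)$ with $\xi_0\mapsto\xi$.

Now $X=X_0\#(S^2\times S^2)$, where $X_0$ is simply connected and its form is indefinite or has rank at most $8$. For such manifolds every automorphism of the intersection form is induced by a diffeomorphism \cite{W2}. Hence $G(\xi)=G(\xi_0)\le2r-m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $m,n\ge2$, diffeomorphisms act transitively on the primitive characteristic classes of any given square \cite{W1,W2}. Theorem \ref{sharp}, applied to both orientations, covers all but finitely many of these orbits. This proves the first claim. For $m=n=2$ the remaining squares are $0$ and $\pm8$. Square $0$ is realized by a connected sum of four lines. Squares $\pm8$ are realized by a connected sum of a cubic and three lines, and they are not realized by spheres \cite{KeM}.
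\end{proof}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item We do not determine the additive constant in Theorem \ref{sharp} for $m\ge4$, nor for $m=3$ and odd $r$. Lowering the coefficient $2$ of $b^+$ in Theorem \ref{main} would improve the slope in the $10/8$-theorem, as one sees by taking for $F$ a line in $Z\#\CP$ with $Z$ spin.
\item For odd $a$ and $b$, Theorem \ref{main} gives $G(a,b)\ge\frac14(a^2+b^2-10)$ in $\CP\#\CP$. We do not claim that the coefficient $\frac14$ is optimal in definite manifolds. See \cite{MMRS} for upper bounds.
\end{enumerate}
\end{remarks}

\section{Monopoles on the product of a circle and a surface}

From now on $g\ge1$. On $V$ and on the neck we identify the spinor bundle with the pull-back of the spinor bundle of $H$. If spinors are antiperiodic in $\theta$, this is done by multiplying them by $e^{i\theta/2}$ and shifting $a$ by $-\frac12d\theta$.

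On a cylinder $\R\times Y$, equations \eqref{SW} are the downward gradient flow equations of the functional
\[
\mathcal L_\eta(a,\phi)=\frac12\int_Ya\wedge da-\int_Ya\wedge d\theta\wedge\eta+\frac12\int_Y\la D_a\phi,\phi\ra .
\]
As in \cite{KM2}, an oriented orthonormal coframe of $Y$ acts on spinors with $e^1e^2e^3=1$. For a critical point $c$, let $\nu(c)$ be the real dimension of the kernel of the Hessian modulo infinitesimal gauge transformations.

Let $K$ be the canonical bundle of $\Sigma$. The $(1,0)$-part $\eta^{1,0}$ is a holomorphic section of $K$. The next lemma is a version of Witten's description of monopoles perturbed by a holomorphic form \cite{Wi}. The reduction to $\Sigma$ follows \cite{MST} and \cite{Wa}.

\begin{lemma}\label{crit}
Let $\eta\ne0$. Then $\mathcal L_\eta$ has finitely many critical points up to gauge. Each of them is irreducible, and is gauge equivalent to one which is independent of $\theta$ and has no $d\theta$-component. For each critical point $c$ there is an effective divisor $E(c)$ on $\Sigma$ such that
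\[
2E(c)\le\Div\eta^{1,0}\qquad\text{and}\qquad\nu(c)\le2\deg E(c).
\]
\end{lemma}

\begin{proof}
\emph{Reduction to $\Sigma$.} Let $\mathcal X$ be the vector space of pairs $x=(a,\phi)$ on $\Sigma$, with its $L^2$-metric and the complex structure $I(a,\phi)=(*a,d\theta\cdot\phi)$. The infinitesimal gauge action is $\kappa_xf=(-df,if\phi)$. It has the moment map $\mu(x)=*da+\frac12\la i\,d\theta\cdot\phi,\phi\ra$, in the sense that $\la d\mu_x(v),f\ra=\la I\kappa_xf,v\ra$.

A configuration on $Y$ consists of a loop $x(\theta)$ in $\mathcal X$ and a $d\theta$-component $b(\theta)\in\Omega^0(\Sigma)$. It is critical if and only if
\begin{equation}\label{loop}
I(\partial_\theta x+\kappa_xb)+\nabla h(x)=0,\qquad\mu(x)=0,
\end{equation}
where $h(x)=\frac12\int_\Sigma\la D_a\phi,\phi\ra+\int_\Sigma a\wedge\eta$.

The Dirac operator of $\Sigma$ anticommutes with $d\theta\cdot$, and $(*a)\cdot\phi=a\cdot d\theta\cdot\phi$. Hence $h$ is the real part of an $I$-holomorphic cubic polynomial on $\mathcal X$. Its imaginary part $h'$ has gradient $I\nabla h$. Both $h$ and $h'$ are invariant under the transformations $e^{if}$, because $\eta$ is closed and coclosed. So \eqref{loop} gives
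\[
\frac d{d\theta}h'(x)=\|\nabla h(x)\|^2 .
\]
Since $x(\theta)$ is a loop, $\nabla h(x)=0$ and $\partial_\theta x+\kappa_xb=0$.

Write $\phi=(\alpha,\bar\beta)$ in the eigenbundles of $d\theta\cdot$, where $\alpha,\beta$ are sections of $K^{1/2}$. The equation $\nabla h=0$ reads
\begin{equation}\label{holo}
(\bar\partial+ia^{0,1})\alpha=0,\qquad(\bar\partial-ia^{0,1})\beta=0,\qquad\alpha\beta=c_0\,\eta^{1,0},
\end{equation}
with a constant $c_0\ne0$. In particular $\phi\ne0$. Integrating $b$ gives a path of gauge transformations of $\Sigma$ which makes $x$ constant. Its endpoint fixes the irreducible $x(0)$, so the path is closed. Thus we may assume that $x$ is constant and $b=0$.

\emph{Finiteness.} There are finitely many possibilities for $\Div\alpha\le\Div\eta^{1,0}$. If two solutions $x,x'$ have the same divisor, then $\alpha'=u\alpha$ and $\beta'=u^{-1}\beta$ for a smooth $u\colon\Sigma\to\C^*$. After a gauge transformation $u$ is positive. Then $x$ and $x'$ are joined by an integral curve $x_t$ of a vector field $I\kappa f$. The function $\la\mu(x_t),f\ra$ vanishes at both ends and has derivative $\|\kappa_{x_t}f\|^2$. So $x=x'$.

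\emph{The Hessian.} Let $A$ be the Hessian of $h$ at a constant solution $x$, and write $\kappa=\kappa_x$. The operator $A$ is symmetric, anticommutes with $I$, and satisfies $A\kappa=0$. The linearization of \eqref{loop} is
\[
I(\partial_\theta v+\kappa b)+Av=0,\qquad\kappa^*Iv=0 .
\]
Pair the first equation with $Av$ over $Y$. The term with $\partial_\theta v$ integrates to zero because $IA$ is symmetric. The term with $\kappa b$ vanishes because $AI\kappa=0$. Hence $Av=0$ and $\partial_\theta v+\kappa b=0$. Modulo gauge we may take $b$ independent of $\theta$. Integrating over $\theta$ then gives $\kappa b=0$, so $b=0$ and $v$ is constant.

If such a $v$ has the form $\kappa f+I\kappa f'$, then $\kappa^*Iv=0$ and $\kappa^*I\kappa=0$ force $f'=0$. So $\nu(c)$ is at most the real dimension of $\ker A$ modulo complexified infinitesimal gauge transformations.

Let $E=E(c)$ be the greatest common divisor of $\Div\alpha$ and $\Div\beta$. Then $2E\le\Div\eta^{1,0}$. An element $(\dot a,\dot\alpha,\dot\beta)$ of $\ker A$ solves the linearization of \eqref{holo}. By the third equation, $f=\dot\alpha/\alpha=-\dot\beta/\beta$ is defined away from $E$. Locally choose a smooth $f_0$ with $\bar\partial f_0=-i\dot a^{0,1}$. By the first two equations, $\dot\alpha-f_0\alpha$ and $\dot\beta+f_0\beta$ are holomorphic. So $f-f_0$ is meromorphic, with poles bounded by $E$. Its polar parts do not depend on $f_0$, and they define a linear map $\ker A\to\C^{\deg E}$. If they vanish, then $f$ is smooth, and the given element is the complexified infinitesimal gauge transformation defined by $f$. Therefore $\nu(c)\le2\deg E$.
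\end{proof}

Degenerate critical points will enlarge the moduli spaces, and we need them to be correspondingly rare. Let $S$ be the unit sphere in $P$. Let $S_e\subset S$ be the set of $\eta$ such that $\Div\eta^{1,0}\ge2E$ for some effective divisor $E$ of degree $e$. It is empty for $e\ge g$. The next lemma is proved in the Appendix.

\begin{lemma}\label{petri}
There is a conformal structure on $\Sigma$ for which each $S_e$ is a compact semialgebraic set of dimension at most $g-1-e$.
\end{lemma}

We fix a metric on $\Sigma$ in this conformal class, and a metric on $Z$ as in Section 1.

\section{The dimension of the limit set under stretching}

Choose self-dual forms $\rho_1,\rho_2,\dots$ supported in the interior of $B$, with dense span in $L^2(B;\Lambda^+)$ and with $\|\rho_j\|_{C^j}\le2^{-j}$. Let $\Lambda$ be the product of countably many copies of the closed unit ball in $P^*$. We give it the product topology and the product of the normalized Lebesgue measures. For $\lambda=(\lambda_j)\in\Lambda$ we use in \eqref{SW} the perturbation
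\[
\rho^\lambda_\eta=\sum_j\lambda_j(\eta)\rho_j .
\]
Let $t$ be the coordinate on the neck. For a configuration $x=(a,\phi)$ put
\[
\mathcal E(x)=\sup|\phi|+\int_V|da|^2+\int_{\mathrm{neck}}\bigl(|\nabla_t\phi|^2+|\iota_{\partial_t}da|^2\bigr),
\]
where $\nabla$ is the spin connection twisted by $ia$.

\begin{lemma}\label{energy}
There is a constant $C_0$ such that $\mathcal E(x)\le C_0$ for all solutions of \eqref{SW} on $Z_T$, for all $T$, all $\eta\in S$ and all $\lambda\in\Lambda$.
\end{lemma}

\begin{proof}
The scalar curvature $s$ and the perturbations are uniformly bounded. So the Lichnerowicz formula and the maximum principle bound $\phi$, and hence $d^+a$, pointwise. Put $\Omega=da-\omega_\eta$ and
\[
\mathfrak e=|\nabla\phi|^2+\frac s4|\phi|^2+4\la da,q(\phi)\ra+|\Omega^-|^2-|\Omega^+|^2 .
\]
By the Lichnerowicz formula and Stokes' theorem, $\int_{Z_T}\mathfrak e=-\int_Z\omega_\eta\wedge\omega_\eta$, which does not depend on $T$. Off the neck, $\mathfrak e\ge|\Omega^-|^2-C$.

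On the neck write $da=dt\wedge\dot a+d_Ya$. There $q(\phi)=\Omega^+$, and $\omega_\eta$ has no $dt$-component. Therefore
\[
4\la dt\wedge\dot a,q(\phi)\ra=2|\dot a|^2+|\Omega^+|^2-|\Omega^-|^2 .
\]
The Lichnerowicz formula on $Y$ and the Dirac equation give
\[
\int_{\{t\}\times Y}\Bigl(|\nabla^Y\phi|^2+\frac s4|\phi|^2+4\la d_Ya,q(\phi)\ra\Bigr)=\int_{\{t\}\times Y}|\nabla_t\phi|^2 .
\]
Hence $\int_{\{t\}\times Y}\mathfrak e=2\int_{\{t\}\times Y}(|\nabla_t\phi|^2+|\dot a|^2)$, and the bound follows.
\end{proof}

Let $V_\infty=V\cup([0,\infty)\times Y)=S^1\times H_\infty$. By a \emph{cap monopole} we mean a triple $(x,\eta,\lambda)$, with $\eta\in S$ and $\lambda\in\Lambda$, in which $x$ solves \eqref{SW} on $V_\infty$ and $\mathcal E(x)\le C_0$.

A bound on $\mathcal E$ controls $\phi$ pointwise, and it controls $da$ in $L^2$ on $V$ and on every band $[t,t+1]\times Y$. By Coulomb gauge fixing and elliptic regularity, solutions with such bounds subconverge, modulo gauge, in $C^\infty$ on compact sets; see \cite{KM1} and \cite[\S5]{KM2}. This has two consequences.
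\begin{enumerate}
\item[(C1)] Any sequence of cap monopoles subconverges to a cap monopole.
\item[(C2)] Any sequence of solutions on $Z_{T_i}$, with $\eta_i\in S$ and $T_i\to\infty$, subconverges on compact subsets of $V_\infty$ to a cap monopole.
\end{enumerate}

For a configuration $x$ on $V_\infty$ put $\mathbf d_xf=(-df,if\phi)$. Let $\mathcal D_x$ be the linearization of \eqref{SW} in $(a,\phi)$, together with the gauge-fixing operator $\mathbf d_x^*$. Let $L^2_{k,\delta}$ be the Sobolev space with norm $\|e^{\delta t}v\|_{L^2_k}$, where $t$ is extended smoothly over $V$. For $\delta>0$, bounded sections lie in $L^2_{0,-\delta}$.

\begin{lemma}\label{index}
After a gauge transformation, a cap monopole $x$ converges in $C^\infty$, as $t\to\infty$, to a critical point $c$ which is independent of $\theta$ and has no $d\theta$-component. Its spinor does not vanish identically on $B$. For small $\delta>0$, the operator $\mathcal D_x\colon L^2_{1,-\delta}\to L^2_{0,-\delta}$ is Fredholm of index $\frac12\nu(c)$. Its cokernel is spanned by finitely many of the forms $\rho_j$.
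\end{lemma}

\begin{proof}
The translates of $x$ subconverge to solutions with $\nabla_t\phi=0$ and $\iota_{\partial_t}da=0$, that is, to critical points. By Lemma \ref{crit} these are finite in number up to gauge, so the limit is unique up to gauge. Take a representative $c$ as in that lemma, and gauge transformations $u_n$ on the bands $[n,n+2]\times Y$ with $u_nx\to c$. Since $c$ has trivial stabilizer, $u_{n+1}u_n^{-1}\to1$ on the overlaps. So the $u_n$ can be patched to a gauge transformation $u$ on the end with $ux\to c$.

Write $u=u_\Sigma e^{ik\theta+if}$, where $u_\Sigma$ is pulled back from $\Sigma$, $k$ is an integer and $f$ is a real function. The factor $e^{ik\theta+if}$ extends over $V_\infty$. It transforms $x$ into a solution with limit $u_\Sigma^{-1}c$, which has the required form. The limit is irreducible, so $\phi|_B\ne0$ by unique continuation.

On the end, $\mathcal D_x$ is asymptotic to $\partial_t+L_c$. Here $L_c$ is the extended Hessian at $c$, a self-adjoint elliptic operator whose kernel has dimension $\nu(c)$. Let $\delta$ be smaller than the absolute value of each non-zero eigenvalue of $L_c$. By \cite{LM}, $\mathcal D_x$ is Fredholm for the weights $\pm\delta$, and
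\[
\ind_{-\delta}-\ind_{\delta}=\nu(c).
\]
Zeroth-order terms which tend to zero at infinity are compact. So in computing these indices we may replace $x$ by a configuration which is pulled back from $H_\infty$ and equals $c$ on the end. Up to a bundle isomorphism, the operator is then $\partial_\theta+Q$, where $Q$ is the formally self-adjoint extended Hessian on $H_\infty$. Its formal adjoint $-\partial_\theta+Q$ is conjugate to it by $\theta\mapsto-\theta$. Passing to the adjoint reverses the weight, so $\ind_\delta=-\ind_{-\delta}$. Hence $\ind_{-\delta}=\frac12\nu(c)$.

Finally, let $w\in L^2_{0,\delta}$ lie in the kernel of the formal adjoint of $\mathcal D_x$ and be orthogonal to all the $\rho_j$. It consists of a negative spinor $\psi$, a self-dual form $\vartheta$ and a function $f$, and $\vartheta|_B=0$. Testing against infinitesimal gauge transformations gives $(\Delta+|\phi|^2)f=0$, so $f=0$. Testing against $1$-forms $\dot a$ supported in $B$ gives $\int\operatorname{Re}\la i\dot a\cdot\phi,\psi\ra=0$. So $\psi$ vanishes on the open subset of $B$ where $\phi\ne0$. By unique continuation $w=0$. As the cokernel is finite-dimensional, finitely many $\rho_j$ span it.
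\end{proof}

A cap monopole need not approach a degenerate limit exponentially fast. We therefore avoid putting a manifold structure on the moduli space, and estimate its Hausdorff measure directly. Let $\mathcal H^d$ denote $d$-dimensional Hausdorff measure.

\begin{lemma}\label{dim}
For almost every $\lambda\in\Lambda$ there is a set $\mathcal K_0\subset L^2(B;S^+)$ with $\mathcal H^g(\mathcal K_0)=0$, such that $\Phi(x)\in S^1\cdot\mathcal K_0$ for every cap monopole $(x,\eta,\lambda)$.
\end{lemma}

\begin{proof}
\emph{A local estimate.} Fix a cap monopole $(x_0,\eta_0,\lambda_0)$ in the gauge of Lemma \ref{index}, with limit $c$, and put $e=\deg E(c)$. Choose $\delta$ as in that lemma, and $N$ such that $\rho_1,\dots,\rho_N$ span the cokernel. Since $\eta_0\ne0$, the operator
\[
\widehat{\mathcal D}\colon L^2_{1,-\delta}\oplus(P^*)^N\to L^2_{0,-\delta},\qquad
\widehat{\mathcal D}(v,\tau)=\mathcal D_{x_0}v-\rho^\tau_{\eta_0},
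\]
is onto. Its kernel has dimension $\frac12\nu(c)+Ng\le e+Ng$. Let $\Pi$ be a bounded projection to this kernel.

For $\varepsilon>0$, let $M$ be the set of triples $(v,\eta,\lambda)$ such that $x_0+v$ solves \eqref{SW} with parameters $(\eta,\lambda)$, and
\[
\mathbf d_{x_0}^*v=0,\qquad\sup|v|\le\varepsilon,\qquad\eta\in S_e,\qquad|\eta-\eta_0|\le\varepsilon .
\]
Elliptic regularity bounds all derivatives of such $v$ uniformly. So $M$ is a compact subset of $L^2_{1,-\delta}\times S_e\times\Lambda$.

Let $(v,\eta,\lambda)$ and $(v',\eta',\lambda')$ be points of $M$ with $\lambda_j=\lambda'_j$ for $j>N$. Put $\tau=\lambda-\lambda'\in(P^*)^N$. The non-linear part of \eqref{SW} is given by a pointwise symmetric bilinear map $\mathcal B$. Subtracting the two equations, we get
\[
\widehat{\mathcal D}(v-v',\tau)=-\mathcal B(v+v',v-v')+\rho^\tau_{\eta-\eta_0}+\omega^+_{\eta-\eta'}+\rho^{\lambda'}_{\eta-\eta'} .
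\]
The norm of the right side in $L^2_{0,-\delta}$ is at most $C\varepsilon(\|v-v'\|+|\tau|)+C|\eta-\eta'|$. Hence, for small $\varepsilon$,
\[
\|v-v'\|_{L^2_{1,-\delta}}+|\tau|\ \le\ C'\bigl(|\Pi(v-v',\tau)|+|\eta-\eta'|\bigr).
\]
Thus the part of $M$ with a fixed tail $(\lambda_j)_{j>N}$ is a Lipschitz image of a subset of $\ker\widehat{\mathcal D}\times S_e$. By Lemma \ref{petri}, this product is a finite union of manifolds of dimension at most
\[
(e+Ng)+(g-1-e)=Ng+g-1 .
\]
So that part of $M$ has $\mathcal H^{Ng+g}$-measure zero. By the coarea inequality \cite[2.10.25]{Fe}, the fibre $M_\lambda$ has $\mathcal H^g$-measure zero for almost every $(\lambda_1,\dots,\lambda_N)$.

The set of $\lambda$ with $\mathcal H^g(M_\lambda)=0$ is Borel, because the Hausdorff content of the fibres of a compact set is upper semicontinuous. By Fubini's theorem this set has full measure in $\Lambda$. The map $v\mapsto\Phi(x_0+v)$ is Lipschitz on $M$. So for almost every $\lambda$ the image of $M_\lambda$ in $L^2(B;S^+)$ has $\mathcal H^g$-measure zero.

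\emph{A countable cover.} The operator $\mathbf d_{x_0}^*\mathbf d_{x_0}=\Delta+|\phi_0|^2$ is strictly positive, since the limit of $x_0$ is irreducible. Its Green's function therefore decays exponentially, and it is invertible between the uniform H\"older spaces $C^{2,1/2}$ and $C^{0,1/2}$ on $V_\infty$. By the implicit function theorem, every configuration which is uniformly $C^2$-close to $x_0$ is gauge equivalent to some $x_0+v$ with $\mathbf d_{x_0}^*v=0$ and $\sup|v|\le\varepsilon$.

Consider all cap monopoles, in the gauge of Lemma \ref{index}, with a given value of $e=\deg E(c)$. For all of them $\eta\in S_e$. Give this set the product of the uniform $C^2$-topology and the topology of $S\times\Lambda$. It is a separable metrizable space, because the configurations converge at infinity. We have shown that each of its points has a neighbourhood which is contained, up to gauge, in one of the sets $M$. So countably many sets $M$ contain all cap monopoles up to gauge. Discard the corresponding null sets in $\Lambda$, and let $\mathcal K_0$ be the union of the images of the fibres $M_\lambda$.
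\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Fix $\lambda$ as in Lemma \ref{dim}, and put $l=\lceil g/4\rceil$. Let $\mathcal K$ be the set of values of $\Phi$ on the cap monopoles with this $\lambda$. It is compact by (C1), and it does not contain $0$ by Lemma \ref{index}. So there is a bounded quaternionic linear map $\pi_1\colon L^2(B;S^+)\to\HH^k$, for some $k$, which has no zero on $\mathcal K$.

The set $A=\pi_1(\mathcal K_0)\smallsetminus\{0\}$ has $\mathcal H^g$-measure zero. Consider the pairs $(y,\pi_2)\in A\times\operatorname{Hom}_\HH(\HH^k,\HH^l)$ with $\pi_2y=0$. Locally they form a Lipschitz image of a subset of $A\times\R^{4kl-4l}$. Since $g\le4l$, this set of pairs has $\mathcal H^{4kl}$-measure zero. So almost every $\pi_2$ has no zero on $A$. For such a $\pi_2$, the map $\pi=\pi_2\pi_1$ has no zero on $\mathcal K\subset S^1\cdot\mathcal K_0$.

Suppose that there were solutions on $Z_T$ with $|\eta|=1$ and $\pi\Phi=0$ for arbitrarily large $T$. The condition $\pi\Phi=0$ is closed and gauge invariant. So by (C2) it would hold for a cap monopole, which is impossible.
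\end{proof}

\section{Trading real equations for quaternionic ones}

Let $\Rt$ be the real line on which $\Pin=S^1\cup jS^1$ acts through $\Pin/S^1=\{\pm1\}$. We write $S(U)$ for the unit sphere of a representation $U$. The following lemma is the $K$-theoretic part of Furuta's theorem \cite{Fu}. We recall the proof in the form given by Bryan \cite{B2}.

\begin{lemma}\label{furuta}
Let $p\ge1$ and $q\ge0$. If there is a $\Pin$-equivariant map
\[
S(\HH^{k+p}\oplus\Rt^{n})\to S(\HH^{k}\oplus\Rt^{n+q}),
\]
then $q\ge2p+1$.
\end{lemma}

\begin{proof}
A map with $q=0$ gives one with $q=1$, so we may assume that $q\ge1$. The join of the map with itself is a map between the spheres of the complexified representations $U_1$ and $U_2$. Its $K$-theoretic degree $\gamma\in R(\Pin)$ satisfies $\lambda_{-1}(U_2)=\gamma\,\lambda_{-1}(U_1)$. The $S^1$-fixed subspaces have different dimensions. So by tom Dieck's character formula, $\gamma$ restricts to zero in $R(S^1)$. Hence $\gamma$ is an integer multiple of $1-\Rt\otimes\C$, and its character at $j$ is even. By the relation above, this character equals $2^{q-2p}$.
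\end{proof}

\begin{proof}[Proof of Proposition \ref{teneight}]
Make the choices of Proposition \ref{cut}, and put $l=\lceil g/4\rceil$. On $Z_T$ consider the Hilbert spaces
\[
U=\{a\in L^2_4(\Lambda^1):d^*a=0\}\oplus L^2_4(S^+)\oplus P,\qquad
U'=L^2_3(\Lambda^+)\oplus L^2_3(S^-)\oplus\HH^l .
\]
The group $\Pin$ acts on spinors and on $\HH^l$ by quaternionic multiplication. It acts on forms and on $P$ as on $\Rt$. The map
\[
\Psi(a,\phi,\eta)=\bigl(d^+a-q(\phi)-\omega_\eta^+-\rho_\eta,\ D_a\phi,\ \pi\Phi(a,\phi)\bigr)
\]
is equivariant, since the perturbation is linear in $\eta$ and $\Phi(-a,j\phi)=j\Phi(a,\phi)$.

Write $\Psi=\ell+\mathcal C$, where $\ell(a,\phi,\eta)=(d^+a-\omega_\eta^+-\rho_\eta,\,D\phi,\,0)$. The map $\mathcal C$ is continuous and takes bounded sets to relatively compact sets. Since $b_1(Z)=0$, the operator $\ell$ is Fredholm with equivariant index
\[
\bigl(-\tfrac1{16}\sigma(Z)-l\bigr)\HH-\bigl(b^+(Z)-g\bigr)\Rt=p\,\HH-q\,\Rt .
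\]
Here $q=b^+(Z)-g$ is non-negative, because the image of $H_2(V;\R)$ is an isotropic subspace of dimension $g$.

The solutions of \eqref{SW} with $d^*a=0$ and $|\eta|\le1$ form a bounded set, by the usual a priori estimates. Choose $R$ larger than their norms, and put
\[
\mathcal O=\{(a,\phi,\eta)\in U:\ \|(a,\phi)\|\le R,\ |\eta|\le1\}.
\]
By the choice of $R$ and by Proposition \ref{cut}, $\Psi$ has no zero on $\partial\mathcal O$. It is proper on closed bounded sets, so $\|\Psi\|\ge2\varepsilon$ on $\partial\mathcal O$ for some $\varepsilon>0$.

Choose a finite-dimensional invariant subspace $U'_0\subset U'$, with orthogonal projection $\Pi_0$, such that $U'_0+\ell(U)=U'$ and $\|\mathcal C-\Pi_0\mathcal C\|\le\varepsilon$ on $\mathcal O$. Put $U_0=\ell^{-1}(U'_0)$. Then $\ell+\Pi_0\mathcal C$ maps $U_0\cap\partial\mathcal O$ equivariantly to $U'_0\smallsetminus\{0\}$. Since $\mathcal O$ is a bounded convex neighbourhood of $0$, radial projection turns this into an equivariant map $S(U_0)\to S(U'_0)$.

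Both $U_0$ and $U'_0$ are sums of copies of $\HH$ and $\Rt$, and their difference is $p\,\HH-q\,\Rt$. By Lemma \ref{furuta}, $q\ge2p+1$.
\end{proof}

\section*{Appendix: Holomorphic $1$-forms with multiple zeros}

\begin{proof}[Proof of Lemma \ref{petri}]
For $g=1$ there is nothing to prove. For $g\ge2$, Gieseker's theorem \cite{G} provides a complex structure on $\Sigma$ such that the multiplication map
\[
H^0(L)\otimes H^0(K\otimes L^{-1})\to H^0(K)
\]
is injective for every line bundle $L$. We fix such a structure.

Let $E$ be an effective divisor of degree $e$ for which there is a non-zero $u\in H^0(K-2E)$. If $s_1,s_2\in H^0(E)$ were independent, then $s_1\otimes s_2u-s_2\otimes s_1u$ would be a non-zero element of the kernel of the multiplication map. So $h^0(E)=1$, and the Riemann--Roch theorem gives $h^0(K-E)=g-e$.

Consider the algebraic variety
\[
\mathcal I_e=\{(E,\zeta)\in\operatorname{Sym}^e\Sigma\times(H^0(K)\smallsetminus\{0\}):\ \Div\zeta\ge2E\}.
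\]
Its image in $H^0(K)$, together with $0$, is a closed algebraic cone $C_e$. Along a holomorphic arc $(E_s,\zeta_s)$ in $\mathcal I_e$, we can write locally $\zeta_s=p_s(z)^2f_s(z)\,dz$. Here $p_s$ is the monic polynomial which defines $E_s$, and $f_s$ is holomorphic in $(s,z)$. The derivative of $\zeta_s$ is divisible by $p_s$, so it lies in $H^0(K-E_s)$. Thus on each smooth stratum of $\mathcal I_e$ the projection to $H^0(K)$ has rank at most $g-e$. Hence $\dim_\C C_e\le g-e$.

The space $P$ is Lagrangian for the form $\int_\Sigma\eta\wedge\eta'$, and $\int_\Sigma\eta\wedge*\eta>0$ for $\eta\ne0$. So $P\cap*P=0$, and $\eta\mapsto\eta^{1,0}$ identifies $P$ with a real form $\R^g\subset\C^g$ of $H^0(K)$. The real points of $C_e$ form a real algebraic cone of dimension at most $g-e$. Its intersection with the unit sphere is $S_e$, which therefore has dimension at most $g-1-e$.
\end{proof}

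\end{document}
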